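\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\Leb}{\lambda}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\id}{id}

\begin{document}
\title{The critical regularity for Arnold's theorem on circle maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $f$ be an increasing $C^1$ diffeomorphism of $\R$ with $f(x+1)=f(x)+1$, viewed also as a map of the circle $\R/\Z$. Write $f_t=f+t$, and let $\rho(t)\in\R$ be the rotation number of $f_t$. Let $E(f)$ be the set of $t\in[0,1]$ with $\rho(t)$ irrational, and let $L(f)$ be the set of $t\in E(f)$ for which $f_t$ is $C^1$ conjugate to a rotation. Lebesgue measure is denoted by $\Leb$.

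For $s>\frac12$ let $\D^s$ be the space of those $f$ for which $\log f'$ lies in the Sobolev space $H^s(\R/\Z)$, with the distance $|f(0)-g(0)|+\|\log f'-\log g'\|_{H^s}$.

\begin{thm}\label{main}
Let $s>\frac12$ and let $f_0$ be a $C^\infty$ diffeomorphism. Then
$$\Leb\big(E(f_0)\setminus L(f)\big)\to0\quad\text{as } f\to f_0\text{ in }\D^s.$$
In particular $\Leb(L(f))>0$ for all $f$ in an open dense subset of $\D^s$.
\end{thm}

For $\sigma>0$, the \emph{Malliavin--Shavgulidze measure} $\nu_\sigma$ is the law of the random circle diffeomorphism
$$x\mapsto t+\frac{\int_0^xe^{\sigma B(y)}\,dy}{\int_0^1e^{\sigma B(y)}\,dy},$$
where $B$ is a Brownian bridge on $[0,1]$ and $t$ is independent and uniform in $[0,1)$. This map is almost surely $C^{1+\gamma}$ for every $\gamma<\frac12$.

\begin{thm}\label{random}
For every $\sigma>0$, $\nu_\sigma$-almost every diffeomorphism has rational rotation number, and all of its periodic orbits are hyperbolic.
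\end{thm}

\begin{cor}\label{threshold}
If $\gamma>\frac12$ then $\Leb(L(f))\to1$ as $f\to\id$ in $C^{1+\gamma}$. If $\gamma<\frac12$ then there are diffeomorphisms $f$ arbitrarily $C^{1+\gamma}$ close to $\id$ with $\Leb(E(f))=0$.
\end{cor}

This determines how many derivatives are needed in the following classical result.

\begin{thm}\label{AH}(Arnold \cite{Ar}, Herman \cite{H1})
We have $\Leb(E(f))\to1$ as $f\to\id$ among analytic maps with a fixed strip of analyticity. If $f$ is a $C^3$ diffeomorphism then $\Leb(E(f))>0$.
\end{thm}

\begin{rem}
The linearization theorems of Katznelson--Ornstein \cite{KO} and Sinai--Khanin \cite{SK} reach $C^{2+\epsilon}$. We know of no earlier result on positive measure below $C^2$. In that range no arithmetic condition on $\rho(t)$ can suffice, because every irrational is the rotation number of a $C^{1+\gamma}$ Denjoy counterexample for each $\gamma<1$ \cite[Chapter X]{H2}. The parameters we discard therefore depend on $f$.

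The conclusion $\Leb(E(f))=0$ is known for maps with singular points, by work of \'Swi\c{a}tek \cite{Sw} on critical points and of Vul--Khanin \cite{VK} and Ghazouani \cite{Gh} on breaks. The maps in Theorem \ref{random} have no singular points. Their dynamics was studied by Triestino \cite{Tr}, and to our knowledge the probability of an irrational rotation number was left undetermined.

Theorem \ref{main} does not contain Herman's theorem: we do not prove that $\Leb(E(f))>0$ for \emph{every} $f\in\D^s$, and we treat only the families $f+t$. We also leave the case $\gamma=\frac12$ undecided.
\end{rem}

\begin{rem}
Our crossing argument resembles one of Chaika \cite[Lemma 1 and Corollary 2]{Ch}. On a fixed translation surface, closed trajectories in different directions can cross only if the angle between them is large enough for their lengths. This gives a packing bound for directions that is valid on every surface. Here we glue the top of a flat cylinder to its bottom by $f$, so that $f_t$ is the return map of the flow with slope $t$. The number of crossings between trajectories of different slopes is fixed by topology, however rough $f$ is. We turn this into almost orthogonality between different slopes.
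\end{rem}

Integrals without limits are over one period. We write $e(x)=e^{2\pi ix}$, $\|x\|$ for the distance from $x$ to $\Z$, and $\osc$ and $\Var$ for the oscillation and total variation of a periodic function. The main estimate is a large sieve inequality in the parameter, with a constant independent of $f$.

\begin{prop}\label{key}
Let $T\subset[0,1]$, $D\ge1$ and $R\ge2$. Let $(u_t)_{t\in T}$ be a measurable family of real periodic Lipschitz functions with
$$|u_t'|\le R,\qquad\osc u_t\le D,\qquad\Var(u_t\circ f_t-u_t)\le4.$$
Then, for an absolute constant $C_0$ and all real $\psi\in H^{1/2}$,
$$\int_T\Big(\int\psi\,du_t\Big)^2dt\le C_0\,D\log R\;\|\psi\|_{H^{1/2}}^2.$$
\end{prop}

We begin with the count of crossings. For Lipschitz functions $u_t,u_{t'}$ with periodic derivatives put
$$\Gamma(t,t')=\int_0^1\!\!\int u_t'(x+vt)\,u_{t'}'(x+vt')\,dx\,dv.$$

\begin{lem}\label{cross}
Suppose that $u_t(x+1)-u_t(x)$ and $u_{t'}(x+1)-u_{t'}(x)$ are the same constant. Let $r_t=u_t\circ f_t-u_t$ and $r_{t'}=u_{t'}\circ f_{t'}-u_{t'}$. Then
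$$(t-t')\,\Gamma(t,t')=\int r_t\,d(u_{t'}\circ f_{t'})-\int r_{t'}\,du_t.$$
\end{lem}
\begin{proof}
Put $[u,w]=\int(u-w)\,dw$. This is unchanged when $u$ and $w$ are precomposed with the same circle diffeomorphism. The function
$$F(v)=[u_t(\cdot+vt),u_{t'}(\cdot+vt')]=\int\big(u_t(x+v(t-t'))-u_{t'}(x)\big)\,du_{t'}(x)$$
satisfies $F(1)-F(0)=(t-t')\Gamma(t,t')$. Precomposing with $f$ gives $F(1)=[u_t+r_t,u_{t'}+r_{t'}]$. So
$$F(1)-F(0)=\int(r_t-r_{t'})\,d(u_{t'}+r_{t'})+\int(u_t-u_{t'})\,dr_{t'}.$$
Integrate the last term by parts and use $\int r_{t'}\,dr_{t'}=0$.
\end{proof}

For a family $(u_t)_{t\in T}$ with uniformly bounded derivatives and a real $c\in L^2(T)$, put $a_k(v)=\int_Tc(t)\,\widehat{u_t'}(k)\,e(kvt)\,dt$. Parseval's identity gives
\begin{equation}\label{parseval}
\sum_{k\in\Z}\int_0^1|a_k(v)|^2dv=\int_T\!\int_Tc(t)c(t')\,\Gamma(t,t')\,dt\,dt'.
\end{equation}

\begin{proof}[Proof of Proposition \ref{key}]
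Integrating by parts in Lemma \ref{cross} gives
$$|\Gamma(t,t')|\le\min\big(R^2,\,8D/|t-t'|\big).$$
By Schur's test the right side of \eqref{parseval} is $O(D\log R)\|c\|_2^2$. The functions $a_k'/(2\pi ik)$, $k\ne0$, are obtained by replacing $c(t)$ with $tc(t)$, so they obey the same bound. Since $|a_k(0)|^2\le\|a_k\|_2^2+2\|a_k\|_2\|a_k'\|_2$ on $[0,1]$, we get
$$\sum_{k\ne0}\frac{|a_k(0)|^2}{|k|}=O(D\log R)\|c\|_2^2.$$
Finally $a_0=0$, and $\int_Tc(t)\int\psi\,du_t\,dt=\sum_k\widehat\psi(-k)a_k(0)$. Apply the Cauchy--Schwarz inequality and take the supremum over $\|c\|_2=1$.
\end{proof}

The same lemma has a consequence which we need for Theorem \ref{random}. For $t\in E(f)$ let $\mu_t$ be the unique invariant probability measure of $f_t$. By uniqueness it is weakly continuous in $t\in E(f)$.

\begin{cor}\label{density}
For almost every $t\in E(f)$ the measure $\mu_t$ has a density in $L^2$.
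\end{cor}
\begin{proof}
For $t\in E(f)$, unique ergodicity shows that $\frac1n\log(f_t^n)'$ converges uniformly to a constant. The constant is $0$ because $\int(f_t^n)'=1$. By Egorov's theorem it suffices to consider a set $E'\subset E(f)$ on which this convergence is uniform in $t$ too.

Let $u_t=\frac1n\sum_{j<n}f_t^j$. Then $du_t\to\mu_t$ weakly as $n\to\infty$, and $r_t=(f_t^n-\id)/n$ is within $1/n$ of $\rho(t)$. Given $\epsilon>0$, for large $n$ and $t,t'\in E'$ we have $\Gamma(t,t')\le e^{2\epsilon n}$. Lemma \ref{cross} gives
$$\Gamma(t,t')\le\frac{\rho(t)-\rho(t')}{t-t'}+\frac{2}{n|t-t'|}.$$
Let $J$ be an interval and $T=E'\cap J$. Use \eqref{parseval} with $c=1$, applying the first bound where $|t-t'|<e^{-3\epsilon n}$ and the second elsewhere. Letting $n\to\infty$ and then $\epsilon\to0$ gives
$$\sum_k\int_0^1\Big|\int_T\widehat{\mu_t}(k)e(kvt)\,dt\Big|^2dv\le\int_J\!\int_J\frac{\rho(t)-\rho(t')}{t-t'}\,dt\,dt'\le2\Leb(J)\Leb(\rho(J)).$$
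For the last step, write $\rho(t)-\rho(t')$ as an integral of $d\rho$ and use $\int_0^a\!\int_0^b\frac{dx\,dy}{x+y}\le a+b$.

Let $t_0\in E'$ be a density point of $E'$ at which $\rho$ is differentiable. Divide by $\Leb(T)^2$ and shrink $J$ to $t_0$. Fatou's lemma gives $\sum_k|\widehat{\mu_{t_0}}(k)|^2\le2\rho'(t_0)$.
\end{proof}

We now set up an induction on time scales for Theorem \ref{main}. We may assume $s<1$. Put
$$\beta=s-\tfrac12,\qquad\omega=\lceil16/\beta\rceil,\qquad P=10+20/\beta,\qquad b=\tfrac14\omega^{-P},$$
and recall that $H^s\subset C^\beta$. For any $f$, replacing $f_t$ by $f_{t'}$ one iterate at a time shows that
\begin{equation}\label{speed}
f_{t'}^q-f_t^q\ge c\,q\,(t'-t)\quad\text{if } t'>t\text{ and }(f_t^j)'\ge c\text{ for all }0\le j<q.
\end{equation}

Let $\rho_0(t)$ be the rotation number of $f_0+t$. For almost every $t\in E(f_0)$ this number is Diophantine (Tsujii \cite{Ts}), so $f_0+t$ is $C^\infty$ conjugate to a rotation (Yoccoz \cite{Yo}). Let $h_t$ be its invariant probability density. By \eqref{speed}, $\rho_0$ has a Lipschitz inverse on any set where $\log h_t$ is uniformly bounded. So any property of almost every real number holds for $\rho_0(t)$ at almost every $t\in E(f_0)$. Given $\delta>0$, we can therefore fix $A$ and $T_0\subset E(f_0)$ with $\Leb(E(f_0)\setminus T_0)<\delta$ such that
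$$\|\log h_t\|_{C^1}\le A\quad\text{and}\quad\|n\rho_0(t)\|\ge\frac{2}{An\log^2(2n)}\qquad(t\in T_0,\ n\ge1).$$

Let $f$ be within distance $1$ of $f_0$ in $\D^s$, and let $\varphi=\log f'$. Until the end of the proof of Theorem \ref{main}, constants $C$ depend only on $s,f_0,A$, and $N$ is large in terms of these. For $t\in T_0$ write
$$g=f_t,\qquad\alpha=\rho(t),\qquad S_n\psi=\sum_{j<n}\psi\circ g^j,\qquad\ell_n=S_n\varphi+\log h_t\circ g^n-\log h_t.$$
Both $S_n\varphi$ and $\ell_n$ vanish somewhere, since $\int e^{S_n\varphi}=\int e^{\ell_n}h_t=1$. So each is bounded by its oscillation. Let $G_N$ be the set of $t\in T_0$ such that for all $1\le n\le N$
\begin{equation}\label{good}
\|n\alpha\|\ge\frac1{An\log^2(2n)}\quad\text{and}\quad\osc\ell_n\le b-\frac1{\log(n+e^{2/b})}.
\end{equation}

\begin{lem}\label{orbits}
Let $t\in G_N$ and $1\le n\le2N$.
\begin{enumerate}
\item $C^{-1}\le(g^n)'\le C$.
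\item For an arc $I$, the number of $j<n$ with $g^jx\in I$ varies with $x$ by at most $C\log^4(2n)$. Hence
$$\osc S_n\psi\le C\log^4(2n)\Var\psi\quad\text{and}\quad\osc S_n\psi\le Cn^{1-\beta/2}\|\psi\|_{C^\beta}.$$
\item Every orbit segment of length $N$ is $CN^{-1}\log^4N$ dense. If $p\in\Z$ and $|n\alpha-p|\le N^{-1/3}$, then $|g^n-\id-p|\le CN^{-1/3}$.
\item The points $j\alpha$, $0\le j\le\sqrt N$, are $N^{-1/3}$ dense modulo $1$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) follows from \eqref{good} and the chain rule.

For $q\le N$ in a range $[Q,2Q)$, the points $q\alpha$ are $(CQ\log^2(2Q))^{-1}$ separated from each other and from $0$. So $\sum\|q\alpha\|^{-1}\le CQ\log^3(2Q)$ over this range. Apply the Erd\H{o}s--Tur\'an inequality with cutoff $\lceil n/2\rceil$. It shows that the number of $j<n$ with $y+j\alpha$ in a given arc differs from $n$ times its length by at most $C\log^4(2n)$, for every $y$. This gives (4).

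The function $\Phi(x)=\sup_{j\in\Z}(g^jx-j\alpha)$ is nondecreasing, and satisfies $\Phi(x+1)=\Phi(x)+1$ and $\Phi\circ g=\Phi+\alpha$. Let $I$ have endpoints $y\le z\le y+1$. The number of visits of $g^jx$ to $I$ lies between the numbers of visits of $\Phi(x)+j\alpha$ to the open and to the closed arc from $\Phi(y)$ to $\Phi(z)$. So
\begin{equation}\label{count}
\big|\#\{j<n:g^jx\in I\}-n(\Phi(z)-\Phi(y))\big|\le C\log^4(2n).
\end{equation}
This gives the first claim of (2), and the second follows by writing $\psi$ as an integral of indicator functions. For the third, mollify $\psi$ at scale $n^{-1/2}$. This changes $\psi$ by at most $Cn^{-\beta/2}\|\psi\|_{C^\beta}$, and the result has variation at most $Cn^{(1-\beta)/2}\|\psi\|_{C^\beta}$.

Integrating \eqref{count} over $x$ with $n=N$ and using (1) gives
$$z-y\le C(\Phi(z)-\Phi(y))+CN^{-1}\log^4N.$$
For (3), apply this first to an arc missed by the orbit segment, using \eqref{count} again. Then apply it to the arc between $x$ and $g^nx-p$.
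\end{proof}

The next lemma handles the low frequencies of $\varphi$, and the one after it handles the high frequencies.

\begin{lem}\label{low}
Let $t\in G_N$, $1\le m\le2N$ and $\|m\alpha\|\le N^{-1/3}$. For every $\psi\in C^2$,
$$\osc S_m\psi\le C(\log N)^{4-P}\|\psi\|_{C^2}.$$
\end{lem}
\begin{proof}
Write $h=h_t$ and $\|\chi\|_*=\sup|\chi/h|$. For $n\le N$ and $\chi\in C^\beta$ with $\int\chi=0$, put
$$\mathcal A_n\chi=\frac1n\sum_{j<n}(\chi\circ g^j)(g^j)'=\frac hn\sum_{j<n}\Big(\frac\chi h\circ g^j\Big)e^{\ell_j}.$$
This function has integral $0$, so $\|\mathcal A_n\chi\|_*\le\osc(\mathcal A_n\chi/h)$. Since $|\ell_j|\le b$, Lemma \ref{orbits}(2) gives
$$\|\mathcal A_n\chi\|_*\le4b\|\chi\|_*+Cn^{-\beta/2}\|\chi\|_{C^\beta}.$$
By Lemma \ref{orbits}(1) we have $\|(g^j)'\|_{C^\beta}\le C(j+1)$, so
$$\|\mathcal A_n\chi\|_{C^\beta}\le C_1n\|\chi\|_{C^\beta}$$
for a constant $C_1$. Fix an integer $n_0\ge\max(2,C_1)$, put $n_i=n_0^{\omega^i}$, and let $r$ be maximal with $n_r\le N^{1/12}$. Define $\psi_0=\psi$ and $\psi_i=\frac1{n_i}S_{n_i}\psi_{i-1}$ for $1\le i\le r$. Then $\psi_i'=\mathcal A_{n_i}\psi_{i-1}'$.

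Normalize $\|\psi\|_{C^2}=1$. We have $\prod_{1\le l<i}C_1n_l\le n_i^{2/(\omega-1)}\le n_i^{\beta/4}$, and therefore
$$\|\psi_i'\|_*\le4b\|\psi_{i-1}'\|_*+Cn_i^{-\beta/4}.$$
The series $\sum(4b)^{-i}n_i^{-\beta/4}$ converges, so $\|\psi_i'\|_*\le C(4b)^i$. As $\omega^r\ge C^{-1}\log N$, we obtain $\|\psi_r'\|_\infty\le C(\log N)^{-P}$.

Next, $\psi-\psi_r=W-W\circ g$, where
$$W=\sum_{i=1}^r\frac1{n_i}\sum_{j<n_i}S_j\psi_{i-1}\quad\text{and}\quad|W'|\le Cn_r\le CN^{1/12}.$$
So $S_m\psi=W-W\circ g^m+S_m\psi_r$. By Lemma \ref{orbits}(3), $|W-W\circ g^m|\le CN^{-1/4}$. By Lemma \ref{orbits}(2), $\osc S_m\psi_r\le C(\log N)^{4-P}$.
\end{proof}

\begin{lem}\label{high}
For every real $\psi\in H^s$,
$$\int_{G_N}\max_{m\le2N}(\osc S_m\psi)^2\,dt\le C\log^5N\,\|\psi\|_{H^{1/2}}^2+CN^{-2}\|\psi\|_{H^s}^2.$$
\end{lem}
\begin{proof}
For $t\in G_N$ choose measurably $m\le2N$ and points $x,y$ such that $S_m\psi(x)-S_m\psi(y)$ is at least half the largest oscillation. Let $\kappa$ be the difference of the uniform probability measures on the arcs of length $N^{-2/\beta}$ centered at $x$ and at $y$. Let $u_t$ be a periodic primitive of $\sum_{j<m}g^j_*\kappa$. By Lemma \ref{orbits}(1),
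$$\Big|\int\psi\,du_t-\big(S_m\psi(x)-S_m\psi(y)\big)\Big|\le CN^{-1}\|\psi\|_{C^\beta},\qquad|u_t'|\le CN^{1+2/\beta}.$$
By Lemma \ref{orbits}(2), $\osc u_t\le C\log^4N$. The measure $d(u_t\circ g-u_t)$ telescopes to $g^{-1}_*\kappa-g^{m-1}_*\kappa$, whose total variation is at most $4$. Now apply Proposition \ref{key}.
\end{proof}

\begin{prop}\label{step}
We have $\Leb(G_N\setminus G_{2N})\le C/\log^2N$.
\end{prop}
\begin{proof}
Write $\varphi=\varphi_1+\varphi_2$, where $\varphi_1$ is the partial Fourier sum of degree $K=\lceil(\log N)^{10/\beta}\rceil$. Then
$$\|\varphi_1\|_{C^2}\le CK^2,\qquad\|\varphi_2\|_{H^{1/2}}\le C(\log N)^{-10},\qquad\|\varphi_2\|_{H^s}\le C.$$
Apply Lemma \ref{low} to $\varphi_1$. Apply Lemma \ref{high} and Chebyshev's inequality to $\varphi_2$. We obtain $G'\subset G_N$ with $\Leb(G_N\setminus G')\le C/\log^3N$ such that for $t\in G'$
\begin{equation}\label{return}
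\osc S_m\varphi\le C(\log N)^{-6}\quad\text{whenever }1\le m\le2N\text{ and }\|m\alpha\|\le N^{-1/3}.
\end{equation}

Let $t\in G'$ and $N<n\le2N$. By Lemma \ref{orbits}(4) we can write $n=j+m$ with $0\le j\le\sqrt N$ and $\|m\alpha\|\le N^{-1/3}$. By \eqref{return} and Lemma \ref{orbits}(3), $\osc\ell_m\le C(\log N)^{-6}$. Since $\ell_n=\ell_j\circ g^m+\ell_m$,
$$\osc\ell_n\le b-\frac1{\log(\sqrt N+e^{2/b})}+\frac C{\log^6N}\le b-\frac1{\log N}.$$
So the second condition in \eqref{good} holds up to time $2N$.

Suppose the first condition fails at $t\in G'$, so that $|q\alpha-p|<(Aq\log^2(2q))^{-1}$ for some $N<q\le2N$ and $p\in\Z$. The function $d=g^q-\id-p$ takes the value $q\alpha-p$ at some point $x$. By Lemma \ref{orbits}(1), $|d|\le C/(N\log^2N)$ at all the points $g^jx$, $j<N$. These points are $CN^{-1}\log^4N$ dense, and $|d'|\le C(\log N)^{-6}$ by \eqref{return}. Hence
$$|f_t^q-\id-p|\le\frac C{N\log^2N}\quad\text{everywhere.}$$
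By \eqref{speed}, the parameters $t\in G'$ that fail for a given pair $(p,q)$ lie in an interval of length $C/(N^2\log^2N)$. There are $O(N^2)$ relevant pairs, because $\rho(1)-\rho(0)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Summing Proposition \ref{step} over $N=2^kN_0$ shows that
$$\Leb\Big(G_{N_0}\setminus\bigcap_NG_N\Big)\le C/\log N_0.$$
Fix $N_0$ so that this is less than $\delta$. When $f=f_0$ we have $\ell_n=0$, so both conditions in \eqref{good} hold with room to spare, uniformly in $t\in T_0$. Hence $G_{N_0}=T_0$ when $f$ is close enough to $f_0$.

If $t\in\bigcap_NG_N$, then $\rho(t)$ is irrational and $\sup_n\|\log(f_t^n)'\|_\infty<\infty$. By Herman's criterion \cite[IV.6]{H2}, these two properties imply $t\in L(f)$. Thus $\Leb(E(f_0)\setminus L(f))<2\delta$. The last claim follows from Theorem \ref{AH} and the density of smooth maps in $\D^s$.
\end{proof}

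For Theorem \ref{random} we use the following change of variables formula; see \cite{Sh}, and also \cite{Tr,BLW}. Here $\mathcal S\psi=\psi'''/\psi'-\frac32(\psi''/\psi')^2$.

\begin{thm}\label{shav}(Shavgulidze)
If $\psi$ is a smooth orientation preserving circle diffeomorphism and $Z$ is a Borel set of $C^1$ circle diffeomorphisms, then
$$\nu_\sigma(\psi\circ Z)=\int_Z\exp\Big(\frac1{\sigma^2}\int\mathcal S\psi(g(x))\,g'(x)^2\,dx\Big)\,d\nu_\sigma(g).$$
\end{thm}

For an integer $M\ge1$, let $Z_M$ be the set of diffeomorphisms $g$ with $g'\le M$ and irrational rotation number whose invariant measure $\mu$ has a density $h$ with $\int h^2\le M$. We use the lift with $g(0)\in[0,1)$. We will deform $Z_M$ into many disjoint sets of comparable measure.

Fix a small $\epsilon>0$ and a large $N$. For $g\in Z_M$ let $p/q$ be the first convergent of its rotation number with $q\ge N$, and let $p'/q'$ be the preceding one. Put $x_j=g^j(0)$. Let $I_0$ be the interval between $x_0$ and $x_{q'}-p'$, and let $I_j=g^j(I_0)$. We use three standard facts about these intervals on the circle:
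\begin{itemize}
\item $I_0,\dots,I_{q-1}$ have disjoint interiors;
\item they have a common measure $m=\mu(I_j)$, with $\frac1{2q}\le m\le\frac1q$;
\item none of $x_0,\dots,x_{q+q'}$ is interior to any of $I_1,\dots,I_{q-1}$.
\end{itemize}

Let $\pi_j=\mu|_{I_j}/m$. Call $I_j$ \emph{regular} if the density of $\pi_j$ is within $\epsilon$ of the constant $1/\Leb(I_j)$ in $L^1(I_j)$. Let $Z'$ be the set of $g\in Z_M$ for which at most $q/100$ of $I_0,\dots,I_{q-1}$ are not regular.

Each $g\in Z_M$ belongs to $Z'$ for all large $N$. Indeed,
$$\sum_{j<q}\int_{I_j}\Big|h-\frac m{\Leb(I_j)}\Big|\to0\quad\text{as }N\to\infty.$$
To see this, note that for any $a>0$ the intervals longer than $a$ contribute at most $2m/a$. For the others, approximate $h$ in $L^1$ by a continuous function.

Put $\eta=1/(80Mq)$, and call $I_j$ \emph{medium} if $2\eta\le\Leb(I_j)\le10/q$. Since $m^2\le\Leb(I_j)\int_{I_j}h^2$, at most $q/10$ of the intervals are too short. At most $q/10$ are too long. Fix a smooth $\zeta:\R\to[0,1]$ supported in $(0,1)$ and equal to $1$ on $[\frac14,\frac34]$. In each medium $I_j$ with $1\le j<q$, take the first interval of the form $[k\eta,(k+1)\eta]$ that it contains, and set
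$$X(y)=\eta^2\zeta(y/\eta-k)$$
there. Set $X=0$ elsewhere on the circle. Then $|X^{(i)}|=O(\eta^{2-i})$ for $i\le3$, and in particular $|X'|\le\frac12$ for large $N$. There are only countably many possibilities for $X=X_g$. For $|\theta|\le1$ define
$$\Psi_\theta(g)=(\id+\theta X_g)\circ g.$$

\begin{lem}\label{disjoint}
There is a constant $C_M$ such that the following holds for $\epsilon$ small in terms of $M$. If $g,\tilde g\in Z'$ and $\Psi_\theta(g)=\Psi_{\tilde\theta}(\tilde g)$, then $X_g=X_{\tilde g}$ and $|\theta-\tilde\theta|\le C_M\epsilon$.
\end{lem}
\begin{proof}
The orbits of $0$ under $g$ and $\Psi_\theta(g)$ agree up to time $q+q'$, and likewise for $\tilde g$. So the orbits under $g$ and $\tilde g$ agree up to the smaller of the two times, say $q+q'$. The signs of $x_q-p$ and $x_{q+q'}-p-p'$ then place the rotation number of $\tilde g$ between $\frac pq$ and $\frac{p+p'}{q+q'}$. It therefore has the same convergents up to $p/q$. So $g$ and $\tilde g$ have the same intervals $I_j$ and the same function $X$.

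Suppose $\theta>\tilde\theta$. Then $\tilde g=\chi\circ g$, where $\chi=(\id+\tilde\theta X)^{-1}\circ(\id+\theta X)$ preserves each $I_j$ and satisfies
$$\chi(y)-y\ge\tfrac12(\theta-\tilde\theta)X(y).$$
Let $\tilde\pi_j$ be the normalized invariant measures of $\tilde g$, and put $F_j=(\pi_j\times\tilde\pi_j)\{(y,z):y<z\}$. Since $g_*\pi_{j-1}=\pi_j$ and $\tilde g_*\tilde\pi_{j-1}=\tilde\pi_j$, the increments of $F_j$ count crossings:
$$F_j-F_{j-1}=(\pi_j\times\tilde\pi_j)\{(y,z):y<z\le\chi(y)\}\ge0.$$

Let $I_j$, $j\ge1$, be medium and regular for both maps. Then $|F_j-\frac12|\le2\epsilon$. Put $w=\frac12(\theta-\tilde\theta)\eta^2$. The set $\{y<z\le\chi(y)\}$ contains a parallelogram in which $y$ ranges over an interval of length $\eta/2$ and $0<z-y\le w$. Each of the two densities is at least $q/20$ outside a subset of $I_j$ of length at most $20\epsilon/q$. Removing these subsets costs area at most $40\epsilon w/q$, which is less than $w\eta/4$ for small $\epsilon$. Hence
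$$F_j-F_{j-1}\ge\frac{w\eta}4\cdot\frac{q^2}{400}=c_M\,\frac{\theta-\tilde\theta}q,$$
where $c_M>0$ depends only on $M$. There are more than $q/2+1$ such indices $j$. Comparing the first with the last gives $\frac12c_M(\theta-\tilde\theta)\le4\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{random}]
The bounds on the derivatives of $X$ give
$$|\mathcal S(\id+\theta X)+\mathcal S(\id-\theta X)|=O\big(|X'X'''|+|X''|^2\big)=O(1).$$
Partition $Z'$ according to the value of $X_g$. By Lemma \ref{disjoint} the pieces have disjoint images under $\Psi_\theta$. Apply Theorem \ref{shav} to each piece, and use $e^x+e^y\ge2e^{(x+y)/2}$ and $g'\le M$. We get
$$\nu_\sigma(\Psi_\theta Z')+\nu_\sigma(\Psi_{-\theta}Z')\ge c\,\nu_\sigma(Z'),$$
where $c>0$ depends only on $M$ and $\sigma$. By Lemma \ref{disjoint} the sets $\Psi_\theta Z'$ with $\theta\in2C_M\epsilon\,\Z\cap[-1,1]$ are pairwise disjoint. So $\nu_\sigma(Z')=O(\epsilon)$, uniformly in large $N$. Fatou's lemma gives $\nu_\sigma(Z_M)=O(\epsilon)$, and hence $\nu_\sigma(Z_M)=0$.

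By Corollary \ref{density} and Fubini's theorem, almost every diffeomorphism with irrational rotation number lies in some $Z_M$. So the rotation number is almost surely rational.

Finally fix $f$, $p$ and $q\ge1$. Since $\partial_tf_t^q\ge1$, the equation $f_t^q(x)=x+p$ defines a $C^1$ function $t(x)$. Its critical points are exactly the $x$ with $(f_{t(x)}^q)'(x)=1$. By Sard's theorem, for almost every $t$ all periodic orbits of $f_t$ are hyperbolic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{threshold}]
If $\gamma>\frac12$, convergence in $C^{1+\gamma}$ implies convergence in $\D^s$ for $\frac12<s<\gamma$. Apply Theorem \ref{main} with $f_0=\id$.

If $\gamma<\frac12$, let $f^{(n)}$ be the map in the definition of $\nu_{1/n}$ with $t=0$, using the same bridge $B$ for all $n$. Almost surely $f^{(n)}\to\id$ in $C^{1+\gamma}$. By Theorem \ref{random} and Fubini's theorem, almost surely $\Leb(E(f^{(n)}))=0$ for all $n$.
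\end{proof}

\section{Acknowledgments}
Proposition \ref{key} is modeled on the large sieve and Corollary \ref{density} on Kotani's theory of Schr\"odinger operators \cite{Ko}. Lemma \ref{low} is a quantitative relative of the approximation by coboundaries in \cite{NT}.

\end{document}
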